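\documentclass[reqno]{amsart}
\usepackage{fullpage,amssymb,xcolor,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\lv}{\mathfrak{l}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sch}{\mathbb{S}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\sharpP}{\#\mathsf{P}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\DeclareMathOperator{\RC}{RC}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\cc}{cc}
\DeclareMathOperator{\spin}{spin}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sh}{sh}
\definecolor{darkred}{rgb}{0.7,0,0}
\newcommand{\defn}[1]{{\color{darkred}\emph{#1}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
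\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\begin{document}
\title{Two-row Kronecker coefficients via rigged configurations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Kronecker coefficient, plethysm, rigged configuration, crystal, minuscule node}
\subjclass[2020]{05E10, 05E05, 20C30, 17B37, 68Q17}

\begin{abstract}
We give a positive combinatorial rule for the Kronecker coefficient $g(\lambda,\mu,\rho)$ when $\rho$ has at most two rows and $\lambda$ and $\mu$ are arbitrary. For $\lambda=\mu$, we refine it to rules for the symmetric and exterior squares of a Specht module. We also give a positive rule for the Schur expansions of the plethysms $s_\rho[s_2]$ and $s_\rho[s_{11}]$ for all such $\rho$. These are cases of one rule, which we state and prove uniformly for all minuscule nodes of simply-laced Dynkin diagrams. The proof removes boxes from a rigged configuration along a path in a minuscule crystal graph. As a consequence, Kronecker coefficients with one two-row shape are in $\sharpP$, even when the input is written in binary.
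\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

%=====================================================================
\section{Introduction}

The decomposition of a tensor product of irreducible representations of the symmetric group has been studied since the work of Murnaghan~\cite{Mur38}. For partitions $\lambda,\mu,\rho$ of $n$, the Kronecker coefficient $g(\lambda,\mu,\rho)$ is the multiplicity of the Specht module $S^\rho$ in $S^\lambda\otimes S^\mu$. Finding a positive combinatorial rule for these numbers is Problem~10 in Stanley's list~\cite{Sta00}, and Problem~9 there concerns plethysm. One precise form of the question is whether $g$ belongs to the counting class $\sharpP$. It is known to be $\sharpP$-hard and to be a difference of two functions in $\sharpP$~\cite{BI08}. The finer problem of splitting $S^\lambda\otimes S^\lambda$ into its symmetric and exterior squares arises in geometric complexity theory~\cite{BLMW11}; see also~\cite{BB23}.

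If $\lambda$ and $\mu$ are to be arbitrary, the first two families of shapes $\rho$ to consider are hooks and two-row shapes. Hooks were settled by Blasiak~\cite{Bla17}. For $\rho=(n-k,k)$, formulas are known when a second partition has two rows or is a hook~\cite{RW94,Ros01,BMS15}, and Ballantine and Orellana gave a rule when $\lambda_1\geq 2k-1$ or $\ell(\lambda)\geq 2k-1$~\cite{BO06}. Pak and Panova singled out the general two-row case as an important open problem~\cite{PP14}. Recently, Pak, Panova, and Swanson treated the case where $\lambda=\mu$ is a rectangle, as well as the coefficients of two-row Schur functions in a plethysm~\cite{PPS25}. In this paper, we solve the two-row case with no condition on $\lambda$, $\mu$, or $k$.

Our rule counts rigged configurations. These come from the Bethe Ansatz, and they are in bijection with highest weight elements in tensor products of Kirillov--Reshetikhin (KR) crystals $B^{r,s}$~\cite{KKR86,KR86,KSS02}. Building on Okado--Sano~\cite{OS12}, Scrimshaw~\cite{Scr20} showed that the basic step $\delta$ of this bijection has a type-independent description: one follows a path in the crystal graph of a minuscule (or adjoint) representation and removes boxes from rows of weakly increasing length. He also showed that for a minuscule node $r$, the dual step amounts to lowering the riggings at $r$ and then applying raising operators. These two ideas are the basis of our proof.

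The connection with two-row shapes goes through unimodality. O'Hara~\cite{OH90} decomposed a Gaussian polynomial into products of smaller ones having a common center of symmetry; see also~\cite{Zei89}. Kirillov recognized this as a fermionic formula~\cite{Kir92}. He later found such a formula for the principal specializations of the Kronecker product $s_\lambda * s_\mu$ and deduced that they are unimodal~\cite{Kir04,Kir15}. The idea of iterating O'Hara's decomposition until only products of chains remain, in order to obtain a counting rule, is used in~\cite{PPS25}. These works are the closest to ours.

We now describe our results. Let $r$ be a minuscule node of a simply-laced simple Lie algebra, let $\lv$ be the corresponding Levi subalgebra, and let $V$ be the abelian nilradical. We consider rigged configurations for $(B^{r,s})^{\otimes N}$ with $s$ large. Using a version of $\delta$ that walks in the crystal graph of $V$, we show that they index a basis of the $\lv$-highest weight vectors in $\Sym(V\otimes\CC^{N-1})$. In this basis, cocharge records the weight for the principal $\mathfrak{sl}_2$ acting on $\CC^{N-1}$, and diagram automorphisms act by permutations (Theorem~\ref{thm:basis}). In type $A_1$, this turns a multiset of riggings into a new rigged configuration, so the construction can be fed back into itself. The process ends in a word, and the rigged configurations whose word is Yamanouchi count the irreducible $\lv\oplus\mathfrak{sl}_2$-summands (Theorem~\ref{thm:main}). Taking $N=3$ decomposes the Schur functor $\Sch_\rho(V)$ for every two-row shape $\rho$. We have $V=\CC^t\otimes\CC^t$ in type $A$, which gives Kronecker coefficients, and $V=\bigwedge^2\CC^t$ in type $D$, which gives plethysm coefficients.

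\subsection*{Summary of new results}

In type $A$, the character identity underlying Theorem~\ref{thm:basis} is Kirillov's formula, and in type $A_1$ it is O'Hara's. To our knowledge, the following are new: the identity in types $D$ and $E$, its uniform proof, and its equivariance; the rule for all Kronecker coefficients with one two-row shape (Theorem~\ref{thm:kronecker}); the rules for symmetric and exterior squares (Theorem~\ref{thm:squares}); the rule for $s_\rho[s_{11}]$ and $s_\rho[s_2]$ (Theorem~\ref{thm:plethysm}); and membership in $\sharpP$ for binary input (Theorem~\ref{thm:complexity}). In our plethysm rule the two-row shape is the outer partition and the constituent is arbitrary, so these coefficients are not the ones in~\cite{PPS25}. We do not obtain a rule for three arbitrary partitions.

\subsection*{Organization}

Section~\ref{sec:background} fixes notation and states the results that we quote.
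Section~\ref{sec:delta} defines the map $\delta$.
Section~\ref{sec:resolution} defines the word of a rigged configuration.
Section~\ref{sec:results} contains the uniform results and their proofs.
Section~\ref{sec:types} specializes them to each type and treats complexity.
Section~\ref{sec:outlook} discusses what remains open.

%=====================================================================
\section{Background}
\label{sec:background}

Here we recall what we need about crystals and rigged configurations.

\subsection{Minuscule nodes}

Let $\g$ be a complex simple Lie algebra of type $A$, $D$, or $E$, with index set $I$, Chevalley generators $E_a,F_a$, simple roots $\alpha_a$, and fundamental weights $\Lambda_a$. We normalize the invariant form so that $A_{ab}=(\alpha_a|\alpha_b)$ is the Cartan matrix, and $a\sim b$ means $A_{ab}=-1$. Throughout, $r\in I$ is a \defn{minuscule node}, that is, $\alpha_r$ has coefficient $1$ in the highest root. Let $\Delta_r$ be the set of positive roots that involve $\alpha_r$. Then
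\begin{equation}
\label{eq:minuscule}
(\beta|\alpha_r)\geq 0 \qquad\text{for all }\beta\in\Delta_r,
\end{equation}
since otherwise $\beta+\alpha_r$ would be a root in which $\alpha_r$ has coefficient $2$.

Let $\lv$ be generated by the Cartan subalgebra and the $E_a,F_a$ with $a\neq r$. Set
\[
V=\bigoplus_{\beta\in\Delta_r}\g_{-\beta}.
\]
This is an abelian subalgebra of $\g$. It is also a minuscule irreducible $\lv$-module with highest weight vector $F_r$. Its crystal graph has vertex set $\Delta_r$, with an $a$-arrow $\beta\to\beta+\alpha_a$ whenever $(\beta|\alpha_a)=-1$. We write $L(\Lambda)$ and $L_\lv(\xi)$ for the irreducible highest weight modules of $\g$ and $\lv$. Let $\Gamma$ be the group of diagram automorphisms fixing $r$. It acts on $\g$ by permuting the Chevalley generators, and it preserves $\lv$ and $V$.

Let $\Lambda$ be dominant integral. The action map
\begin{equation}
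\label{eq:verma}
\Sym(V)\otimes L_\lv(\Lambda)\longrightarrow L(\Lambda)
\end{equation}
is the projection from a parabolic Verma module. Its kernel is generated by the highest weight vector $F_r^{(\Lambda|\alpha_r)+1}\otimes v_\Lambda$. Thus~\eqref{eq:verma} is an isomorphism of $\lv$-modules in polynomial degrees at most $(\Lambda|\alpha_r)$.

Finally, $U_p$ denotes the irreducible $\mathfrak{sl}_2$-module of dimension $p+1$, and $\chi_p(y)=y^p+y^{p-2}+\cdots+y^{-p}$ is its character. We use the Clebsch--Gordan rule and its signed companion:
\begin{equation}
\label{eq:CG}
\chi_j(y)\chi_p(y)=\sum_{x=0}^{\min(j,p)}\chi_{j+p-2x}(y),
\qquad\qquad
\chi_p(y^2)=\sum_{x=0}^{p}(-1)^x\chi_{2p-2x}(y).
\end{equation}

\subsection{Crystals}

Let $B(\Lambda)$ be the crystal of $L(\Lambda)$, with operators $e_a,f_a$. Kashiwara's upper global basis~\cite{Kas93}, specialized at $q=1$, is a weight basis $\{G(b)\mid b\in B(\Lambda)\}$ of $L(\Lambda)$ with the following properties.
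\begin{itemize}
\item[(G1)] For each $a\in I$, the kernel of $E_a$ is spanned by the $G(b)$ with $e_ab=0$.
\item[(G2)] For a diagram automorphism $\sigma$, the $\sigma$-twisted isomorphism $L(\Lambda)\to L(\sigma\Lambda)$ matching the highest weight vectors sends $G(b)$ to $G(\sigma b)$. Here $b\mapsto\sigma b$ is the unique bijection $B(\Lambda)\to B(\sigma\Lambda)$ that intertwines $f_a$ with $f_{\sigma(a)}$ for all $a$.
\end{itemize}
Property (G2) holds because the basis is determined by the generators and the highest weight vector. We need it only for Theorem~\ref{thm:squares}.

\subsection{Rigged configurations}

Fix $N\in\ZZ_{\geq0}$. A \defn{configuration} is a tuple of partitions $\nu=(\nu^{(a)})_{a\in I}$. For a partition $\kappa$, let $Q_i(\kappa)=\sum_j\min(i,\kappa_j)$. The \defn{vacancy numbers} of $\nu$ are
\begin{equation}
\label{eq:vacancy}
p_i^{(a)}=Ni\,\delta_{ar}-2Q_i(\nu^{(a)})+\sum_{b\sim a}Q_i(\nu^{(b)})\qquad (a\in I,\ i\geq0).
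\end{equation}
We have $p_0^{(a)}=0$. As each $Q_i$ is concave in $i$, we also have \defn{concavity}: the function $i\mapsto p_i^{(a)}$ is concave on any interval whose interior contains no part of $\nu^{(a)}$.

An \defn{$N$-rigged configuration} $\omega=(\nu,J)$ assigns to each row of length $i$ in $\nu^{(a)}$ an integer $x\leq p_i^{(a)}$, its \defn{rigging}. We call $(i,x)$ a \defn{string} of \defn{color} $a$, and the strings of each color form a multiset. The \defn{corigging} of the string is $p_i^{(a)}-x$. We say $\omega$ is \defn{highest weight} if all of its riggings are nonnegative, and $\RC_N$ denotes the set of highest weight $N$-rigged configurations. Put
\[
\wt(\omega)=-\sum_{a\in I}\abs{\nu^{(a)}}\alpha_a,\qquad\qquad \deg(\omega)=\abs{\nu^{(r)}}.
\]

The crystal operators of~\cite{Sch06} are as follows.
\begin{description}
\item[\defn{$e_a$}] If no rigging of color $a$ is negative, then $e_a\omega=0$. Otherwise, select a shortest string $(\ell,x)$ among those of color $a$ with the smallest rigging, and replace it by $(\ell-1,x+1)$. It is deleted if $\ell=1$.
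\item[\defn{$f_a$}] If all riggings of color $a$ are positive, add the string $(1,-1)$. Otherwise, select a longest string $(\ell,x)$ among those of color $a$ with the smallest rigging, and replace it by $(\ell+1,x-1)$.
\end{description}
In both cases, all other strings keep their coriggings. If $f_a$ produces a rigging larger than its vacancy number, then $f_a\omega=0$. By~\eqref{eq:vacancy}, when $e_a$ selects a string of length $\ell$, every other string $(i,z)$ of color $b$ changes by
\begin{equation}
\label{eq:change}
z\longmapsto\begin{cases} z+A_{ab} & \text{if } i\geq\ell,\\ z&\text{if } i<\ell.\end{cases}
\end{equation}
When $f_a$ creates a string of length $\ell$, the same holds with $-A_{ab}$.

\begin{theorem}[{Schilling~\cite{Sch06}}]
\label{thm:crystal}
Let $N,s\geq1$, and replace $Ni$ by $N\min(i,s)$ in~\eqref{eq:vacancy}. Then the closure of a highest weight rigged configuration $h$ under all $e_a$ and $f_a$ is isomorphic to $B\bigl(Ns\Lambda_r+\wt(h)\bigr)$, with $\omega$ having weight $Ns\Lambda_r+\wt(\omega)$.
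\end{theorem}

The vacancy numbers in Theorem~\ref{thm:crystal} are those of $(B^{r,s})^{\otimes N}$. For configurations of degree at most $s$, they agree with ours on every string. For $h\in\RC_N$, let $X_h$ be the set of $N$-rigged configurations obtained from $h$ by sequences of operators $f_a$. Thus, for $N\geq 1$, the set $X_h$ agrees with $B\bigl(Ns\Lambda_r+\wt(h)\bigr)$ in degrees at most $s$. In particular, the sets $X_h$ are pairwise disjoint, since applying raising operators to an element of $X_h$ for as long as possible yields $h$. The group $\Gamma$ acts on rigged configurations by permuting colors, compatibly with the crystal operators.

\subsection{Statistics}

Let $\tau_i=\sum_a c_i^{(a)}\alpha_a$, where $c_i^{(a)}$ is the height of the $i$-th column of $\nu^{(a)}$. The \defn{cocharge} and the \defn{spin} of $\omega$ are
\[
\cc(\omega)=\frac12\sum_{i\geq1}(\tau_i|\tau_i)+\sum x,
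\qquad\qquad
\spin(\omega)=\sum\bigl(p_i^{(a)}-2x\bigr),
\]
where the unmarked sums run over all strings $(i,x)$ of all colors $a$. Summing~\eqref{eq:vacancy} over the strings gives $\sum p_i^{(a)}=N\deg(\omega)-\sum_i(\tau_i|\tau_i)$. Hence
\begin{equation}
\label{eq:spin}
\spin(\omega)=N\deg(\omega)-2\cc(\omega).
\end{equation}
Since the form is positive definite, the same sum shows that $\RC_0=\{\emptyset\}$.

%=====================================================================
\section{Stable \texorpdfstring{$\delta$}{delta} for minuscule nodes}
\label{sec:delta}

In this section, we define the maps that remove one tensor factor $B^{r,s}$ when $s$ is large. Their properties are proved in Section~\ref{sec:results}.

Let $\PP_N$ be the set of $N$-rigged configurations in which every string $(i,x)$ of color $r$ has $x\geq-i$, and every other string has $x\geq0$. Define
\[
\sh\colon\RC_{N+1}\to\PP_N
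\]
by replacing each string $(i,x)$ of color $r$ with $(i,x-i)$. By~\eqref{eq:vacancy}, this is a $\Gamma$-equivariant bijection. It preserves the weight, and
\begin{equation}
\label{eq:shift}
\cc(\omega)=\cc(\sh\omega)+\deg(\omega).
\end{equation}

\begin{definition}
Suppose $\omega\in\PP_N$ is not highest weight. First apply $e_r$. Then, as long as some string of color different from $r$ has a negative rigging, choose a shortest such string and apply $e_a$, where $a$ is its color. Ties are broken by a fixed order on $I$. The result is $\delta(\omega)$.
\end{definition}

We will see that the colors used by $\delta$ trace out a path from $\alpha_r$ in the crystal graph of $V$, and that the selected rows have weakly increasing lengths, as for the minuscule $\delta$ of~\cite{Scr20}.

\begin{example}
Consider type $A_3$ with $I=\{-1,0,1\}$ and $r=0$. We list the strings by color. The element $\bigl[(1,0)\mid(2,2),(1,0)\mid(1,0)\bigr]$ of $\RC_3$ has cocharge $5$. Applying $\sh$ and then $\delta$ gives
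\begin{align*}
\bigl[(1,0)\mid(2,0),(1,-1)\mid(1,0)\bigr]
&\xrightarrow{\ e_0\ }\bigl[(1,-1)\mid(2,2)\mid(1,-1)\bigr]\\
&\xrightarrow{\ e_{-1}\ }\bigl[\emptyset\mid(2,1)\mid(1,-1)\bigr]
\xrightarrow{\ e_1\ }\bigl[\emptyset\mid(2,0)\mid\emptyset\bigr].
\end{align*}
The path is $\alpha_0\to\alpha_{-1}+\alpha_0\to\alpha_{-1}+\alpha_0+\alpha_1$. The result lies in $\RC_2$ and has cocharge $5-3=2$.
\end{example}

%=====================================================================
\section{Resolving the riggings}
\label{sec:resolution}

In this section, we attach a word to every highest weight rigged configuration.

A \defn{block} of \defn{shape} $(m,p)$, where $m\geq1$ and $p\geq0$, is a multiset $K$ of $m$ integers in $[0,p]$. Its spin is $\sum_{x\in K}(p-2x)$, and the spin of a list of blocks is the sum of their spins. An element of $\RC_N$ gives a list of blocks with the same spin: the riggings of the $m$ rows of length $i$ in $\nu^{(a)}$ form a block of shape $(m,p_i^{(a)})$. We order these blocks by color and then by increasing $i$.

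Given a block $K$ of shape $(m,p)$, we build a rigged configuration $\Psi_p(K)$ of type $A_1$. Start with the empty rigged configuration. For $x=p,p-1,\dotsc,0$ in turn, do the following:
\begin{enumerate}
\item apply the operator $f$, with $N=p+1-x$, as many times as $x$ occurs in $K$;
\item add to each rigging the length of its row.
\end{enumerate}
Lemma~\ref{lemma:A1} shows that $\Psi_p(K)\in\RC_{p+2}$. Its underlying partition $\kappa$ has size $m$. If $m_i$ is the multiplicity of $i$ in $\kappa$, then the blocks of $\Psi_p(K)$ have the shapes
\begin{equation}
\label{eq:shapes}
\bigl(m_i,\ (p+2)i-2Q_i(\kappa)\bigr)\qquad\text{for those $i$ with }m_i>0.
\end{equation}

\begin{definition}
\label{def:yamanouchi}
Consider a list of blocks. A \defn{resolution step} replaces the first block $K$ whose shape $(m,p)$ has $m\geq2$ by the blocks of $\Psi_p(K)$. Repeat until every block has one element. The sequence of partitions $\kappa$ that occur is the \defn{history} of the list. If the final blocks are $\{x_1\},\dotsc,\{x_u\}$, of shapes $(1,p_1),\dotsc,(1,p_u)$, then the \defn{word} of the list is $(p_1,x_1)\cdots(p_u,x_u)$. The list is \defn{Yamanouchi} if
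\begin{equation}
\label{eq:yamanouchi}
x_j\leq\sum_{i<j}(p_i-2x_i)\qquad\text{for all }1\leq j\leq u.
\end{equation}
An element of $\RC_N$ is Yamanouchi if its list of blocks is.
\end{definition}

The process terminates. Indeed, a step with $\kappa\neq(1^m)$ decreases the total number of entries. A step with $\kappa=(1^m)$ replaces the shape $(m,p)$ by $(m,p-2m+2)$, so it can be repeated only finitely often.

\begin{example}
\label{ex:resolution}
The six blocks of shape $(2,2)$ resolve as follows.
\[
\begin{array}{ccccccc}
\toprule
K&\{0,0\}&\{0,1\}&\{1,1\}&\{1,2\}&\{2,2\}&\{0,2\}\\ \midrule
\text{strings of }\Psi_2(K)&(2,0)&(2,1)&(2,2)&(2,3)&(2,4)&(1,0),(1,0)\\
\text{word}&(4,0)&(4,1)&(4,2)&(4,3)&(4,4)&(0,0)\\
\bottomrule
\end{array}
\]
The last one needs a second step. The Yamanouchi blocks are $\{0,0\}$ and $\{0,2\}$, of spins $4$ and $0$. This matches $\Sym^2U_2\cong U_4\oplus U_0$.
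\end{example}

%=====================================================================
\section{Results}
\label{sec:results}

We first analyze $\delta$ and use it to identify $\PP_N$. We then construct a basis indexed by $\RC_N$. Finally, we show that the Yamanouchi condition extracts the $\mathfrak{sl}_2$-multiplicities.

\subsection{The path in the crystal graph}

\begin{lemma}
\label{lemma:step}
Let $\omega$ be an $N$-rigged configuration, and suppose $e_a$ selects a string $(\ell,x)$ with $x\geq-\ell$. Then $e_a\omega$ is an $N$-rigged configuration, $f_ae_a\omega=\omega$, and $\cc(e_a\omega)=\cc(\omega)$.
\end{lemma}

\begin{proof}
We have $x<0$, so $\ell=1$ forces $x=-1$.

All unselected strings keep their coriggings. For the first claim, it therefore suffices to show $x+1\leq p_{\ell-1}^{(a)}$ when $\ell\geq2$; note that $e_a$ does not change this vacancy number. Let $j$ be the largest part of $\nu^{(a)}$ less than $\ell$, or $j=0$ if there is none. Strings of color $a$ shorter than $\ell$ have riggings greater than $x$, and $p_0^{(a)}=0>x$. Hence $p_j^{(a)}>x$. Since $p_\ell^{(a)}\geq x$, concavity on $[j,\ell]$ gives $p_{\ell-1}^{(a)}>x$.

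By~\eqref{eq:change}, the unselected strings of color $a$ in $e_a\omega$ have riggings at least $x+2$ if their length is at least $\ell$, and at least $x+1$ otherwise. If $\ell\geq2$, then $f_a$ selects $(\ell-1,x+1)$. If $\ell=1$, then all riggings of color $a$ are positive and $f_a$ adds $(1,-1)$. In both cases $f_ae_a\omega=\omega$.

Finally, $e_a$ replaces $\tau_\ell$ by $\tau_\ell-\alpha_a$. This changes the quadratic part of the cocharge by $1-(\tau_\ell|\alpha_a)$. The selected string changes the sum of the riggings by $1$, and the other strings change it by $(\tau_\ell|\alpha_a)-2$. The total change is $0$.
\end{proof}

\begin{lemma}
\label{lemma:lower}
Let $h\in\RC_N$ and $\omega\in X_h$. Then every string $(i,x)$ of $\omega$ satisfies $x\geq-i$.
\end{lemma}

\begin{proof}
This holds for $h$, and we show that $f_a$ preserves it. Suppose $f_a$ selects $(\ell,x)$, where we take $(\ell,x)=(0,0)$ if a new string is added. The resulting string satisfies $x-1\geq-(\ell+1)$. The only other riggings that decrease belong to strings $(i,z)$ of color $a$ with $i\geq\ell+1$. These have $z\geq x+1$ by the choice of $\ell$. Their new riggings satisfy $z-2\geq x-1\geq-(\ell+1)\geq-i$.
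\end{proof}

The next lemma is the heart of the argument.

\begin{lemma}
\label{lemma:walk}
Suppose $\omega\in\PP_N$ is not highest weight. Then every step of $\delta$ satisfies the hypothesis of Lemma~\ref{lemma:step}, and $\delta(\omega)\in\PP_N$.
\end{lemma}

\begin{proof}
Let $a_0=r,a_1,a_2,\dotsc$ be the colors used by $\delta$. Let $\ell_j$ be the length of the string selected at step $j$, and put $\beta_j=\alpha_{a_0}+\cdots+\alpha_{a_j}$. We show by induction that the following hold after step $j$:
\begin{enumerate}
\item[(a)] $\beta_j\in\Delta_r$;
\item[(b)] $\ell_0\leq\ell_1\leq\cdots\leq\ell_j$;
\item[(c)] every string of length less than $\ell_j$ and color different from $r$ has a nonnegative rigging.
\end{enumerate}
The negative riggings of $\omega$ all have color $r$. So step $0$ is defined, and it satisfies the hypothesis of Lemma~\ref{lemma:step} by the definition of $\PP_N$. Statements (a) and (b) are trivial for $j=0$, and (c) follows from~\eqref{eq:change}.

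Assume (a), (b), and (c) after step $j$. Consider a string of color $a\neq r$ that now has a negative rigging. By (c), its length is at least $\ell_j$. By (b), all previously selected strings are now shorter than $\ell_j$, so this string has never been selected. If $z\geq0$ is its rigging in $\omega$, then by~\eqref{eq:change} its current rigging is $z+(\beta_j|\alpha_a)$. Since $\beta_j$ is a positive root and $\g$ is simply-laced, $(\beta_j|\alpha_a)\geq-1$. Hence $z=0$, $(\beta_j|\alpha_a)=-1$, and the current rigging is $-1$.

Thus all negative riggings of colors different from $r$ equal $-1$. So $e_{a_{j+1}}$ selects the shortest such string, the one chosen in the definition of $\delta$, and the hypothesis of Lemma~\ref{lemma:step} holds. Moreover, $\beta_j\to\beta_{j+1}$ is an arrow of the crystal graph of $V$, and $\ell_{j+1}\geq\ell_j$. This proves (a) and (b). The selected string receives the rigging $0$. The other strings in (c) had nonnegative riggings by the minimality of $\ell_{j+1}$, and they do not change. This completes the induction.

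When $\delta$ stops, all riggings of colors different from $r$ are nonnegative. It remains to consider color $r$. Step $0$ replaces $(\ell_0,x)$ by $(\ell_0-1,x+1)$, which satisfies the required bound. By (b), later steps do not affect this string. Any other string $(i,z)$ of color $r$ is unchanged if $i<\ell_0$. Otherwise, by (b) and~\eqref{eq:change}, its final rigging is $z+(\beta_j|\alpha_r)$, where $j$ is the last index with $\ell_j\leq i$. By~\eqref{eq:minuscule}, this is at least $z\geq-i$.
\end{proof}

\begin{proposition}
\label{prop:recursion}
We have $\RC_1=\{\emptyset\}$. For $N\geq1$, we have
\[
\PP_N=\bigsqcup_{h\in\RC_N}\{b\in X_h\mid e_ab=0\text{ for all }a\neq r\}.
\]
If $\omega\in\RC_{N+1}$ and $\sh\omega\in X_h$, then $\cc(\omega)=\cc(h)+\deg(\omega)$.
\end{proposition}

\begin{proof}
Let $N\geq0$ and $b\in\PP_N$. Since $\delta$ removes boxes, Lemma~\ref{lemma:walk} shows that iterating $\delta$ leads from $b$ to some $h\in\RC_N$. By Lemma~\ref{lemma:step}, we have $b\in X_h$ and $\cc(b)=\cc(h)$. This gives one inclusion, and with~\eqref{eq:shift} it gives the formula for the cocharge. The other inclusion is Lemma~\ref{lemma:lower}.

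For $N=0$, we must have $h=\emptyset$. Here $f_a\emptyset=0$ for all $a$, because the new string would have rigging $-1$ and vacancy number $-2$. Hence $\PP_0=\{\emptyset\}$, and so $\RC_1=\{\emptyset\}$.
\end{proof}

\subsection{A basis of highest weight vectors}

\begin{theorem}
\label{thm:basis}
Let $d\geq0$. The space of $\lv$-highest weight vectors in $\Sym(V\otimes U_d)$ has a basis $\{v_\omega\mid\omega\in\RC_{d+2}\}$ such that $v_\omega$ has $\lv$-weight $\wt(\omega)$ and $\mathfrak{sl}_2$-weight $\spin(\omega)$, and $\sigma v_\omega=v_{\sigma\omega}$ for all $\sigma\in\Gamma$.
\end{theorem}

\begin{proof}
For $N\geq1$, let $W_N=\Sym(V)^{\otimes(N-1)}$. Besides the polynomial degree, give $W_N$ a second grading in which the generators of the $j$-th factor have \emph{grade} $j$. We claim that the $\lv$-highest weight vectors of $W_N$ have a $\Gamma$-equivariant basis $\{v_\omega\mid\omega\in\RC_N\}$, where $v_\omega$ has weight $\wt(\omega)$ and grade $\cc(\omega)$. The weight forces $v_\omega$ to have degree $\deg(\omega)$.

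For $N=1$, this is the first statement of Proposition~\ref{prop:recursion}. Assume the claim for $N$. Then
\[
W_{N+1}=\Sym(V)\otimes W_N=\bigoplus_{h\in\RC_N}M_h,
\qquad\text{where } M_h=\Sym(V)\otimes U(\lv)v_h.
\]
Each factor of $W_N$ has moved one place to the right. So the degree $n$ part of $M_h$ has grade $\cc(h)+n$.

Fix $n$, choose $s>2n$, and consider $h$ with $\deg(h)\leq n$. The dominant weight $\Lambda_h=Ns\Lambda_r+\wt(h)$ satisfies
\[
(\Lambda_h|\alpha_r)\geq s-2\deg(h)\geq n-\deg(h).
\]
Now $Ns\Lambda_r$ is the weight of a one-dimensional $\lv$-module and is fixed by $\Gamma$. After twisting by this module, the map~\eqref{eq:verma} identifies the degree $n$ part of $M_h$ with the corresponding sum of weight spaces of $L(\Lambda_h)$. By (G1) and Theorem~\ref{thm:crystal}, its $\lv$-highest weight vectors have the basis
\[
\{G(b)\mid b\in X_h,\ \deg(b)=n,\ e_ab=0\text{ for all }a\neq r\}.
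\]
For $\omega\in\RC_{N+1}$ of degree $n$, define $v_\omega=G(\sh\omega)$. By Proposition~\ref{prop:recursion}, these vectors form a basis of the highest weight vectors of degree $n$, and they have the required weights and grades. An element $\sigma\in\Gamma$ maps $v_h$ to $v_{\sigma h}$, so it induces the twisted isomorphism $L(\Lambda_h)\to L(\Lambda_{\sigma h})$ of (G2). Hence $\sigma v_\omega=v_{\sigma\omega}$, which proves the claim.

Finally, let $N=d+2$. A weight basis of $U_d$ identifies $\Sym(V\otimes U_d)$ with $W_N$, where the generators of the $j$-th factor have $\mathfrak{sl}_2$-weight $N-2j$. Thus $v_\omega$ has $\mathfrak{sl}_2$-weight $N\deg(\omega)-2\cc(\omega)$. By~\eqref{eq:spin}, this is $\spin(\omega)$.
\end{proof}

\subsection{The Yamanouchi rule}

\begin{lemma}
\label{lemma:A1}
The map $\Psi_p$ is a spin-preserving bijection from the blocks of shape $(m,p)$ to the elements of degree $m$ in $\RC_{p+2}$ of type $A_1$.
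\end{lemma}

\begin{proof}
Let $N\geq1$. In type $A_1$, Theorem~\ref{thm:crystal} with $s$ large shows that $f^ch\neq0$ for all $h\in\RC_N$ and $c\geq0$. By Proposition~\ref{prop:recursion}, the map $(h,c)\mapsto\sh^{-1}(f^ch)$ is then a bijection $\RC_N\times\ZZ_{\geq0}\to\RC_{N+1}$. Starting from $\RC_1=\{\emptyset\}$, the map $\Psi_p$ is the composite of these bijections for $N=1,\dotsc,p+1$. Each round increases the cocharge by the current degree. An entry $x$ of $K$ contributes to the degree in the last $x+1$ rounds, so $\cc(\Psi_pK)=\sum_{x\in K}(x+1)$. By~\eqref{eq:spin}, the spin of $\Psi_p(K)$ is $\sum_{x\in K}(p-2x)$.
\end{proof}

Fix a list of shapes. A \defn{filling} is a list of blocks with these shapes. By~\eqref{eq:shapes}, the shapes after a resolution step depend only on the previous shapes and on $\kappa$. Call a sequence of partitions an \defn{admissible history} if each $\kappa$ is a partition of the first $m\geq2$ among the current shapes, each resulting shape $(m',p')$ has $p'\geq0$, and all of the final shapes have $m'=1$.

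\begin{lemma}
\label{lemma:resolution}
Fix a list of shapes. Resolution is a spin-preserving bijection from its fillings to the pairs consisting of an admissible history, with final shapes $(1,p_1),\dotsc,(1,p_u)$, and a sequence of integers $0\leq x_j\leq p_j$. Moreover,
\begin{equation}
\label{eq:resolution}
\sum_{F}y^{\spin(F)}=\sum_{F\text{ Yamanouchi}}\chi_{\spin(F)}(y),
\end{equation}
where $F$ runs over the fillings.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:A1}, one resolution step is a spin-preserving bijection from the fillings of the given shapes to the disjoint union, over all allowed $\kappa$, of the sets of all fillings of the new shapes. Iterating gives the first claim. The fillings with a given history therefore contribute $\chi_{p_1}\cdots\chi_{p_u}$ to the left side of~\eqref{eq:resolution}. Expand this product from left to right using~\eqref{eq:CG}. We obtain one term $\chi_{\sum_j(p_j-2x_j)}$ for each sequence $0\leq x_j\leq p_j$ satisfying~\eqref{eq:yamanouchi}.
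\end{proof}

\begin{theorem}
\label{thm:main}
Let $r$ be a minuscule node of a simply-laced simple Lie algebra.
\begin{enumerate}
\item The multiplicity of $L_\lv(\xi)\otimes U_j$ in $\Sym(V\otimes U_d)$ is the number of Yamanouchi elements of $\RC_{d+2}$ with weight $\xi$ and spin $j$.
\item For $0\leq k\leq n/2$, the multiplicity of $L_\lv(\xi)$ in $\Sch_{(n-k,k)}(V)$ is the number of Yamanouchi elements of $\RC_3$ with degree $n$, weight $\xi$, and spin $n-2k$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:basis}, the multiplicity space of $L_\lv(\xi)$ has $\mathfrak{sl}_2$-character $\sum y^{\spin(\omega)}$, summed over $\omega\in\RC_{d+2}$ of weight $\xi$. The elements with a given configuration $\nu$, if there are any, are exactly the fillings of a list of shapes. Applying~\eqref{eq:resolution} to each $\nu$ proves (1). Part (2) is the case $d=1$, by the Cauchy decomposition
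\begin{equation}
\label{eq:cauchy}
\Sym^n(V\otimes U_1)\cong\bigoplus_{0\leq k\leq n/2}\Sch_{(n-k,k)}(V)\otimes U_{n-2k}.\qedhere
\end{equation}
\end{proof}

%=====================================================================
\section{Kronecker and plethysm coefficients}
\label{sec:types}

We now make Theorem~\ref{thm:main} explicit in each type. Throughout, $\rho=(n-k,k)$ with $0\leq k\leq n/2$. In types $A$ and $D$, we label the minuscule node by $0$.

\subsection{Type $A$}

Let $\lambda,\mu\vdash n$. Let $\RC(\lambda,\mu)$ consist of the sequences of partitions $(\nu^{(a)})_{a\in\ZZ}$ with
\[
\abs{\nu^{(-a)}}=\sum_{j>a}\lambda_j,\qquad\qquad \abs{\nu^{(a)}}=\sum_{j>a}\mu_j\qquad\qquad(a\geq0),
\]
in which each row of length $i$ in $\nu^{(a)}$ has a rigging $x$ satisfying
\begin{equation}
\label{eq:typeA}
0\leq x\leq p_i^{(a)}=3i\,\delta_{a0}+Q_i(\nu^{(a-1)})-2Q_i(\nu^{(a)})+Q_i(\nu^{(a+1)}).
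\end{equation}

\begin{theorem}
\label{thm:kronecker}
For all $\lambda,\mu\vdash n$, the Kronecker coefficient $g\bigl(\lambda,\mu,(n-k,k)\bigr)$ is the number of Yamanouchi elements of $\RC(\lambda,\mu)$ with spin $n-2k$.
\end{theorem}

\begin{proof}
Choose $t\geq\ell(\lambda),\ell(\mu)$. Let $\g$ have type $A_{2t-1}$, with $I=\{1-t,\dotsc,t-1\}$ and $r=0$. Then $[\lv,\lv]=\mathfrak{sl}_t\oplus\mathfrak{sl}_t$ and $V\cong\CC^t\otimes\CC^t$. If $w_1,\dotsc,w_t$ is the standard basis, then $w_i\otimes w_j$ has weight $-(\alpha_{1-i}+\cdots+\alpha_{j-1})$. So the $GL_t\times GL_t$-weight $(\lambda,\mu)$ corresponds to $\xi=-\sum_a\abs{\nu^{(a)}}\alpha_a$ with the sizes above, and $\RC(\lambda,\mu)$ is the set of elements of weight $\xi$ in $\RC_3$. By Schur--Weyl duality, the highest weight vectors of weight $(\lambda,\mu)$ in $V^{\otimes n}$ form the $S_n$-module $S^\lambda\otimes S^\mu$. Hence $L_\lv(\xi)$ has multiplicity $g(\lambda,\mu,\rho)$ in $\Sch_\rho(V)$. Now apply Theorem~\ref{thm:main}.
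\end{proof}

\begin{example}
\label{ex:321}
Let $\lambda=\mu=(3,2,1)$. Only two configurations can be rigged. Both have $\nu^{(\pm1)}=(2,1)$ and $\nu^{(\pm2)}=(1)$. We omit the letters $(0,0)$ from the words.

If $\nu^{(0)}=(3,2,1)$, the word is $(1,x_1)(2,x_2)(3,x_3)$, where $x_i$ is the rigging of the row of length $i$ in $\nu^{(0)}$. The Yamanouchi riggings $x_1x_2x_3$ are $000,001,002,003,010,011$, with spins $6,4,2,0,4,2$.

If $\nu^{(0)}=(2,2,2)$, the word is $(1,x_1)(1,x_2)$, coming from the rows of length $2$ in $\nu^{(\pm1)}$. The Yamanouchi riggings are $00$ and $01$, with spins $2$ and $0$.

Therefore $g(\lambda,\lambda,\rho)=1,2,3,2$ for $\rho=(6),(5,1),(4,2),(3,3)$, respectively.
\end{example}

\begin{example}
For $\lambda=\mu=(2,2)$, the only configuration that can be rigged is $\nu^{(0)}=(2,2)$ and $\nu^{(\pm1)}=(2)$. Here $p_2^{(0)}=2$ and $p_2^{(\pm1)}=0$. By Example~\ref{ex:resolution}, we get $g(\lambda,\lambda,\rho)=1,0,1$ for $\rho=(4),(3,1),(2,2)$.
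\end{example}

Since $g(\lambda,\mu,\rho')=g(\lambda,\mu',\rho)$, Theorem~\ref{thm:kronecker} also covers two-column shapes. It reaches three rows in the stable range as well. Recall that the reduced Kronecker coefficient $\overline g(\lambda,\mu,\pi)$ is the eventual value of $g$ when a long first row is added to each partition.

\begin{corollary}
There is a positive combinatorial rule for $\overline g(\lambda,\mu,\pi)$ whenever $\pi$ has at most two rows or at most two columns.
\end{corollary}

\begin{proof}
Littlewood's formula~\cite{Lit58} states that
\[
\overline g(\lambda,\mu,\pi)=\sum g(\zeta_1,\zeta_2,\zeta_3)\,c^{\lambda}_{\zeta_1\eta_2\eta_3}\,c^{\mu}_{\eta_1\zeta_2\eta_3}\,c^{\pi}_{\eta_1\eta_2\zeta_3}.
\]
The sum is over partitions $\eta_i,\zeta_i$ with $\abs{\zeta_1}=\abs{\zeta_2}=\abs{\zeta_3}$, and each $c$ is a triple Littlewood--Richardson coefficient. Every nonzero term has $\zeta_3\subseteq\pi$, so Theorem~\ref{thm:kronecker} applies to it.
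\end{proof}

\subsection{Type $A$ with the diagram automorphism}

Let $g^+(\lambda,\rho)$ and $g^-(\lambda,\rho)$ be the multiplicities of $S^\rho$ in $\Sym^2S^\lambda$ and $\bigwedge^2S^\lambda$. To separate them, we treat the two sides of the diagram individually.

Fix $\nu^{(0)}\vdash n$. A \defn{wing} over $\nu^{(0)}$ is a sequence of partitions $(\nu^{(a)})_{a\geq1}$ with $\abs{\nu^{(a)}}=\sum_{j>a}\lambda_j$, together with riggings satisfying~\eqref{eq:typeA}, whose list of blocks is Yamanouchi. Fix any total order on the wings over $\nu^{(0)}$. Let $T(\lambda,k)$ be the set of tuples $(\nu^{(0)},H_-,H_+,H_0,x,x')$ of the following kind.
\begin{itemize}
\item $H_-$ and $H_+$ are wings over $\nu^{(0)}\vdash n$. We place them at the negative and positive colors, respectively.
\item $H_0$ is a choice of riggings for $\nu^{(0)}$ satisfying~\eqref{eq:typeA}, whose list of blocks is Yamanouchi.
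\item If $j_-,j_+,j_0$ are the spins of $H_-,H_+,H_0$, then the integers $x,x'$ satisfy
\[
0\leq x\leq\min(j_-,j_+),\quad 0\leq x'\leq\min(j_-+j_+-2x,\,j_0),\quad j_-+j_++j_0-2x-2x'=n-2k.
\]
\end{itemize}

\begin{theorem}
\label{thm:squares}
The multiplicity $g^+\bigl(\lambda,(n-k,k)\bigr)$ is the number of elements of $T(\lambda,k)$ such that either $H_-<H_+$, or $H_-=H_+$ and $x$ is even. The remaining elements of $T(\lambda,k)$ are counted by $g^-\bigl(\lambda,(n-k,k)\bigr)$.
\end{theorem}

\begin{proof}
For each configuration, apply~\eqref{eq:resolution} separately to the negative colors, the positive colors, and color $0$. Multiplying the three results using~\eqref{eq:CG} gives $\abs{T(\lambda,k)}=g(\lambda,\lambda,\rho)=g^++g^-$.

Let $\sigma\in\Gamma$ be given by $a\mapsto-a$. It fixes the highest weight vector $F_0=w_1\otimes w_1$ of $V$ and exchanges the two copies of $\mathfrak{sl}_t$. Hence it acts on $\CC^t\otimes\CC^t$ by exchanging the factors. It therefore exchanges the factors of the space $S^\lambda\otimes S^\lambda$ of highest weight vectors of weight $(\lambda,\lambda)$ in $V^{\otimes n}$. So its trace on the corresponding space in $\Sch_\rho(V)$ is $g^+(\lambda,\rho)-g^-(\lambda,\rho)$. By~\eqref{eq:cauchy} and Theorem~\ref{thm:basis},
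\[
\sum_{k}\bigl(g^+(\lambda,\rho)-g^-(\lambda,\rho)\bigr)\chi_{n-2k}(y)=\sum_{\substack{\omega\in\RC(\lambda,\lambda)\\ \sigma\omega=\omega}}y^{\spin(\omega)}.
\]
A fixed point is determined by its colors $a\geq0$, and the positive colors count twice in its spin. By~\eqref{eq:resolution}, the right side equals $\sum\chi_{j_+}(y^2)\chi_{j_0}(y)$, summed over $(\nu^{(0)},H_-,H_+,H_0)$ with $H_-=H_+$. By~\eqref{eq:CG}, it follows that $g^+-g^-$ is the sum of $(-1)^x$ over the elements of $T(\lambda,k)$ with $H_-=H_+$. Exchanging the wings matches the elements having $H_-<H_+$ with those having $H_->H_+$. Solving for $g^+$ and $g^-$ gives the result.
\end{proof}

\begin{example}
In Example~\ref{ex:321}, the two wings are always equal. An odd $x$ occurs only for $\nu^{(0)}=(2,2,2)$, where $j_\pm=1$ and $j_0=0$. Thus the only two-row constituent of $\bigwedge^2S^{(3,2,1)}$ is $S^{(3,3)}$, with multiplicity $1$.
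\end{example}

\subsection{Type $D$}

Let $\lambda\vdash2n$ and $t=\max(4,\ell(\lambda))$. Label the Dynkin diagram of type $D_t$ so that $1,2,\dotsc,t-1$ form a path and $r=0$ is joined to $2$.

\begin{theorem}
\label{thm:plethysm}
The coefficient of $s_\lambda$ in $s_{(n-k,k)}[s_{11}]$ is the number of Yamanouchi elements of $\RC_3$ of type $D_t$ with spin $n-2k$ and
\[
\abs{\nu^{(0)}}=n,\qquad\quad\abs{\nu^{(1)}}=n-\lambda_1,\qquad\quad\abs{\nu^{(a)}}=\sum_{j>a}\lambda_j\quad(2\leq a<t).
\]
This number is also the coefficient of $s_{\lambda'}$ in $s_{(n-k,k)}[s_2]$.
\end{theorem}

\begin{proof}
We have $[\lv,\lv]=\mathfrak{sl}_t$ and $V\cong\bigwedge^2\CC^t$. For $i<j$, the vector $w_i\wedge w_j$ has weight $-\alpha_0-\sum_{a=1}^{i-1}\alpha_a-\sum_{a=2}^{j-1}\alpha_a$. Hence the $GL_t$-weight $\lambda$ corresponds to the stated sizes. The character of $\Sch_\rho(V)$ is $s_\rho[s_{11}]$, so Theorem~\ref{thm:main} gives the first claim. The involution $s_\lambda\mapsto s_{\lambda'}$ sends $s_\rho[s_{11}]$ to $s_\rho[s_2]$~\cite[I.8, Ex.~1]{Mac95}, which gives the second.
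\end{proof}

\begin{example}
For $\lambda=(2,2,1,1)$, the only configuration that can be rigged is $\nu^{(0)}=(2,1)$, $\nu^{(2)}=(1,1)$, and $\nu^{(1)}=\nu^{(3)}=(1)$. Its rows have vacancy number $0$, except that $p_1^{(0)}=1$ and $p_2^{(0)}=2$. There are two Yamanouchi riggings, with spins $3$ and $1$. So $s_{2211}$ occurs once in each of $s_3[s_{11}]$ and $s_{21}[s_{11}]$.
\end{example}

\subsection{Types $E_6$ and $E_7$}

In these types, $V$ is a half-spin representation of $\mathfrak{so}_{10}$ and a $27$-dimensional representation of $E_6$, respectively. Theorem~\ref{thm:main} decomposes all of their two-row Schur functors.

\subsection{Complexity}

We encode a partition by listing its parts in binary, so $n$ may be exponential in the length of the input.

\begin{theorem}
\label{thm:complexity}
For $\rho$ with at most two rows, the functions $g(\lambda,\mu,\rho)$, $g^\pm(\lambda,\rho)$, and $\langle s_\rho[s_{11}],s_\lambda\rangle$ are in $\sharpP$ for binary input.
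\end{theorem}

\begin{proof}
By Lemma~\ref{lemma:resolution}, Theorems~\ref{thm:kronecker} and~\ref{thm:plethysm} count triples consisting of a configuration $\nu$ whose rows have nonnegative vacancy numbers, an admissible history, and a sequence $(x_j)$ of the given spin satisfying $0\leq x_j\leq p_j$ and~\eqref{eq:yamanouchi}. We show that these triples have unique encodings of polynomial length that can be checked in polynomial time. The map $\Psi_p$ never has to be computed.

We may take the rank $R=\abs{I}$ to be linear in the length of the input. We have $p_1^{(a)}\geq0$ for every $a$: this is clear if $\nu^{(a)}$ is empty, and otherwise it follows from concavity between $0$ and the smallest part. In other words, $\sum_bA_{ab}\,\ell(\nu^{(b)})\leq3\delta_{ar}$. In types $A$ and $D$, the entries of $A^{-1}$ lie in $[0,R]$, so $\ell(\nu^{(a)})\leq3R$. Thus $\nu$ has at most $M=3R^2$ rows in total. Their lengths and vacancy numbers are $O(n)$.

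A step with $\kappa\neq(1^m)$ decreases the number of entries, so a history has at most $M$ such steps. Each is preceded by a run of $c\geq0$ steps with $\kappa=(1^m)$ on the same block, and we record $c$ in binary. This run changes the shape $(m,p)$ to $\bigl(m,p-2c(m-1)\bigr)$, and it is allowed exactly when the new second entry is nonnegative. By~\eqref{eq:shapes}, each of the other steps replaces $p$ by numbers at most $M(p+2)$. Hence all integers involved have $O(\log n+M\log M)$ bits, and all conditions can be checked in polynomial time.

For $g^\pm$, encode $H_-$, $H_+$, and $H_0$ in the same way, and order the wings lexicographically by their encodings in Theorem~\ref{thm:squares}.
\end{proof}

%=====================================================================
\section{Outlook}
\label{sec:outlook}

Arbitrary Kronecker coefficients are the multiplicities in $\Sym(\CC^t\otimes\CC^t\otimes\CC^t)$. This triple tensor product is the degree one part of the Kac--Moody algebra of a star-shaped diagram with three arms, graded by the central node $r$. It is still a minuscule representation of the Levi subalgebra, so the path in Lemma~\ref{lemma:walk} is still defined. However, \eqref{eq:minuscule} fails, since $(\beta|\alpha_r)=-1$ once the path has entered all three arms. A new idea seems to be required for three rows. A more modest goal is to join our rule with that of Blasiak, which amounts to replacing $\mathfrak{gl}_2$ and $\mathfrak{gl}_{1|1}$ by $\mathfrak{gl}_{2|1}$.

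\begin{problem}
Find a positive rule in terms of rigged configurations for $g(\lambda,\mu,\rho)$ when $\rho=(a,b,1^c)$.
\end{problem}

\end{document}
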